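\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\bS}{\mathbf S}
\newcommand{\fo}{\mathfrak o}
\newcommand{\tfo}{\tilde{\mathfrak o}}
\newcommand{\pt}[1]{\langle #1\rangle}
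\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Syn}{Syn}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sha}{Sha}

\begin{document}

\title[An equivariant formula in arbitrary dimension]{On an equivariant Birch and Swinnerton-Dyer formula over bases of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an equivariant formula for the leading terms at $s=1$ of the $L$-series of a smooth commutative group scheme over a quasi-projective $\F_p$-scheme, twisted by the characters of a Galois cover. The base may have any dimension and any singularities, and there is no restriction on degeneration or ramification at infinity. The formula is an exact and unconditional equality in relative $K$-theory at every prime, including $p$. For abelian schemes we also allow general orders as coefficients. Over a curve, the result removes the finite indeterminacy from the main theorem of Burns, Kakde and Kim.
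\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $A$ be an abelian variety over a global function field $K$ of characteristic $p$, and let $L/K$ be a finite Galois extension with group $G$.

Kato and Trihan \cite{KT} proved the Birch and Swinnerton-Dyer conjecture for $A$ on the assumption that one primary component of its Tate--Shafarevich group is finite. Burns, Kakde and Kim \cite[Conj.~4.3]{BKK} refined the conjecture to an equality in $K_0(\Z[G],\mathbb R[G])$, which compares the leading terms of all twists of the $L$-series with a Selmer complex and a complex of coherent cohomology. Under the same finiteness assumption over $L$, their main theorem \cite[Th.~4.10]{BKK} gives this equality modulo a finite subgroup of $K_0(\Z_p[G],\Q_p[G])$, and they show that the subgroup is zero if $A$ is semistable and $L/K$ is tame. Kim, Tan, Trihan and Tsoi \cite{KTTT} have since derived explicit formulas for individual characters from this theorem. The $p$-adic congruences between different characters, however, are governed by the torsion that it leaves undetermined.

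In this article we prove an exact formula of this kind in every dimension. The curve is replaced by an arbitrary quasi-projective $\F_p$-scheme $U$, the extension by an arbitrary $G$-torsor over $U$, and the abelian variety by an arbitrary smooth commutative quasi-projective group scheme over $U$. From the \'etale cohomology of the group scheme we construct a Selmer complex $\bS_\ell$ for each prime $\ell$, and from its Lie algebra a coherent Euler characteristic $\chi^{\rm coh}_\ell$. Theorem \ref{main} asserts that $\bS_\ell$ is perfect, that it determines the orders of vanishing at $s=1$, and that the equivariant leading term $Z^*$ satisfies
\[ \partial_\ell(Z^*)=\chi^*(\bS_\ell)-\chi_\ell^{\rm coh}\quad\text{in } K_0(\Z_\ell[G],\Q_\ell[G]). \]
No finiteness, semisimplicity or resolution of singularities is assumed. For abelian schemes, $\Z[G]$ can be replaced by any order of endomorphisms, subject to a projectivity condition of the sort used by Burns and Flach \cite{BF}.

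The case of a curve shows that the conjecture of \cite{BKK} holds in full, for any reduction and any ramification, once one primary component of $\Sha(A/L)$ is finite (Corollary \ref{curves}). We do not prove this finiteness, which is the only part of that conjecture that remains.

There are several related results without a group action. Geisser and Suzuki \cite{GS} treat one-motives over curves, Milne \cite{Mi} treats zeta functions of smooth projective varieties, and Keller \cite{Kel} treats abelian schemes over such varieties, mainly away from $p$. The $p$-adic formulas of Brinon and Trihan \cite{BT}, Kato \cite{Ka} and Mondal \cite{Mo} are stated in terms of syntomic complexes of $F$-crystals or $F$-gauges. The prime-to-$p$ part of our theorem is a routine consequence of Grothendieck's trace formula.

At $p$ the difficulty is that the rigid cohomology of a wild cover does not, in general, come from a perfect complex of $\Z_p[G]$-modules, because its Euler characteristic involves Swan conductors. We therefore compare the Selmer complex with $p$-adic cohomology only approximately. After a reduction to affine space, we show that the Selmer complex of modulus $N$ is computed modulo $p^n$ by a finite truncation of Dwork's Frobenius matrices, where $n$ is \emph{proportional to $N$}. After a generic unramified twist, the truncated complex is annihilated by $p^{o(N)}$. For large $N$ the congruence therefore forces an isomorphism.

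The use of small subgroups at the boundary goes back to \cite{KT}, and the comparison with syntomic complexes to Bauer \cite{Ba} and Trihan and Vauclair \cite{TV}. The analysis is that of Dwork \cite{Dw} and Serre \cite{Se}. Trace formulas are used in a similar spirit, with coefficients of characteristic $p$, by V.~Lafforgue \cite{La} and Taelman \cite{Ta}. The linear precision rests on an overconvergence theorem of Ambrosi \cite{Am}.

In \S\ref{sL} and \S\ref{sA} we define the $L$-series and the complexes, and in \S\ref{sS} we state the results. The reduction to affine space is made in \S\ref{sP}, the approximate comparison is proved in \S\ref{sSyn}, and the Frobenius matrices are studied in \S\ref{sF}. The proofs are completed in \S\ref{sProof}.

\subsection{}
Throughout, $\Lambda$ is an order in a finite-dimensional semisimple $\Q$-algebra with centre $\zeta$. We set $\Lambda_\ell=\Z_\ell\otimes\Lambda$ and $\zeta_\ell=\Q_\ell\otimes\zeta$. The simple $\overline\Q\otimes\Lambda$-modules are denoted $V_\rho$, and elements of $\zeta$ and $\zeta_\ell$ are described by their components at each $\rho$.

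Sheaves and cohomology are \'etale unless stated otherwise. For an $\F_p$-scheme $X$ we write $\overline X$ for its base change to $\overline\F_p$ and $\Fr$ for the geometric Frobenius. Mapping fibres are denoted by $\fib$, and for a complex $C$ we write $C/n$ for $C\otimes^{\mathbb L}\Z/n$.

\section{Leading terms of $L$-series}\label{sL}

We fix a quasi-projective $\F_p$-scheme $U$ and a commutative group scheme $B$ over $U$ with an action of $\Lambda$, of one of the following two kinds.
\begin{itemize}
\item[(G)] $\Lambda=\Z[G]$ for a finite group $G$, and $B=\Res_{U'/U}(\cA_{U'})$, where $U'\to U$ is a $G$-torsor and $\cA$ is a smooth commutative quasi-projective group scheme over $U$.
\item[(O)] $\Lambda$ is arbitrary and $B$ is an abelian scheme. The Tate modules of its geometric fibres are projective over $\Lambda_\ell$ for $\ell\ne p$, and $\Lie B$ and $\omega_{B^t}$ are locally projective over $\cO_U\otimes\Lambda$.
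\end{itemize}
In case (G) the group $B$ is \'etale locally $\cA\otimes\Z[G]$, so $\Lie B$ is locally projective over $\cO_U\otimes\Lambda$ in both cases.

For a closed point $x$ of $U$ let $\pi_x$ be the Frobenius endomorphism of $B_x$. For $\ell\neq p$ we set
\[ Z_\rho(t)=\prod_x\det\bigl(1-t^{\deg x}\pi_x^{-1}\mid \Hom_\Lambda(V_\rho,\overline\Q_\ell\otimes V_\ell B_x)\bigr)^{-1},\]
where degrees are taken over $\F_p$. We think of $t$ as $p^{1-s}$. In case (G), with $\cA$ an abelian scheme, this is the Hasse--Weil--Artin series $L_U(\cA,\check\rho,s)$; compare \cite[Rem.~2.3]{BKK}.

The space $V_\ell B_x$ depends only on the semi-abelian quotient of $B_x^0$. Traces of endomorphisms on it are therefore rational, independent of $\ell$, and equal to the traces on the Dieudonn\'e module of that quotient. Hence $Z=(Z_\rho)_\rho$ lies in $\zeta[[t]]$ and is independent of $\ell$. It is a rational function, by Grothendieck's theorem applied on a stratification of $U$. We can thus define $r=(r_\rho)_\rho$ and $Z^*\in\zeta^\times$ by
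\[ Z_\rho(t)\sim Z_\rho^*\cdot(1-t)^{r_\rho}\qquad(t\to1). \]

\section{Arithmetic complexes}\label{sA}

We choose a projective $\F_p$-scheme $X$, an effective Cartier divisor $D$ with $X\setminus D=U$, and a vector bundle $\cL$ on $X$ with an action of $\Lambda$ that extends $\Lie B$. Such data exist: one takes any projective compactification and any $\Lambda$-stable coherent extension, and blows up outside $U$ to make the boundary Cartier and to flatten the extension \cite[Th.~5.2.2]{RG}. We write $j:U\to X$ for the inclusion.

\subsection{Small points}
Let $\Spec O\subset X$ be an open set on which $D$ has an equation $z$ and $\cL$ has a basis. A \emph{chart} is an affine open neighbourhood $W$ of the zero section of $B$ over $O[1/z]$, together with a presentation
\begin{equation}\label{chart}
\cO(W)=O[1/z][y,w]/(w-h(y,w)),\qquad h_i\in(y,w)^2 .
\end{equation}
Here $y=(y_1,\dots,y_g)$ and $w$ are tuples of variables that vanish on the zero section, $y$ is \'etale, and $dy$ is dual to the basis of $\cL$ at the origin.

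Charts exist. Indeed, quasi-projectivity gives an affine neighbourhood of the zero section, which we shrink until a choice of $y$ is \'etale. A presentation with invertible Jacobian then takes the form \eqref{chart} after a linear change of variables and equations. The definition uses only a smooth pointed scheme and a lattice in its tangent space, so it applies equally to $B\times B$.

\begin{lemma}\label{small}
Fix finitely many charts, and finitely many pointed morphisms $f$ between them, defined near the origin, whose derivatives $df$ at the origin preserve the lattices. There is an integer $c>0$ with the following properties. Let $\fo$ be a henselian local $O$-algebra in which $z$ is neither a unit nor a zero-divisor, and let $J\subset z^c\fo$ be an ideal.
\begin{itemize}
\item[(i)] For each vector $a$ with entries in $J$ there is a unique point $\pt a\in W(\fo[1/z])$ with $y=a$ and all $w_i\in z^c\fo$. It satisfies $w_i\in J$.
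\item[(ii)] One has $f(\pt a)=\pt{a'}$, where $a'\equiv df(a)$ modulo $z^{1-c}J^2$.
\item[(iii)] If $J=z^N\fo$ and $df$ is surjective, or bijective, on lattices, then so is $a\mapsto a'$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $f$ is defined where some $u\in1+(y,w)$ is invertible. If $y',w'$ are the coordinates on its target, then $y'\circ f-df(y)$ and $w'\circ f$ are quotients of elements of $(y,w)^2$ by powers of $u$. Choose $c$ so that $z^{c-1}$ clears the denominators in these elements, in $u$ and in $h$.

For $N\ge c$, substitute $(y,w)=z^N(y_0,w_0)$ and divide all equations by $z^N$. They become integral, and linear modulo $z$, while $u\equiv1$ modulo $z$. Hensel's lemma now gives (iii) and the first assertion of (i). The ideal $\mathfrak b$ generated by the $w_i(\pt a)$ satisfies $\mathfrak b\subset z(J+\mathfrak b)$, so $\mathfrak b\subset J$ by Nakayama's lemma. Claim (ii) follows.
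\end{proof}

We cover $X$ by finitely many open sets with charts. We apply the lemma to the changes of chart, to addition and inversion, and to a set of additive generators of $\Lambda$. For a coherent ideal $J\subset\cO_X(-cD)$ we let
\[ B(J)\subset j_*B \]
be the sheaf of sections that vanish modulo $J$ over $U$ and whose germ at each geometric point of $D$ has the form $\pt a$ with $a\in J\cL$. This is a sheaf of $\Lambda$-modules, and its stalk at such a point is the set of all these $\pt a$. Two choices of charts give the same sheaf once $c$ is large enough.

Put $J^+=J^2((c-1)D)$. The coordinates $y$ induce an isomorphism of sheaves of $\Lambda$-modules
\begin{equation}\label{lin}
B(J)/B(J^+)\cong J\cL/J^+\cL .
\end{equation}
Over $U$ this is the deformation theory of a smooth group, and along $D$ it follows from Lemma \ref{small}(ii). If $J^+\subset J'\subset J$, then $B(J')$ corresponds to $J'\cL$.

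\subsection{Local conditions}
Over a curve one can choose $\cL$ to be locally projective over $\cO_X\otimes\Lambda$. The next definition avoids any such requirement in higher dimension.

\begin{definition}
A \emph{local condition} consists of an integer $m\ge0$, a bounded complex $\cQ$ of vector bundles on $X$ with $\Lambda$-action, and a morphism of complexes of $\cO_X\otimes\Lambda$-modules $\cQ\to\cL/\cL(-mD)$, such that
\[ \cK=\fib\bigl(\cL\oplus\cQ\to\cL/\cL(-mD)\bigr) \]
is perfect over $\cO_X\otimes\Lambda$.
\end{definition}

If $\cL$ is locally projective over $\cO_X\otimes\Lambda$, one can take the \emph{trivial} local condition $m=0$, $\cQ=0$, for which $\cK=\cL$.

\begin{lemma}
A local condition always exists.
\end{lemma}

\begin{proof}
We use an argument familiar from the work of Thomason and Trobaugh \cite{TT}. Resolve $\cL$ by finite sums of sheaves $\cO_X(-k)\otimes\Lambda$, and let $\cK$ be the part of the resolution in degrees at least $-d$, where $d=\dim X$. There is an exact triangle $\cK\to\cL\to\cM[d+1]$ with $\cM$ coherent. Since $\cL|_U$ is locally projective,
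\[ \varinjlim_m\Ext^{d+1}_{\cO_X\otimes\Lambda}(\cL(-mD),\cM)=H^{d+1}(U,\mathcal Hom_{\cO_U\otimes\Lambda}(\cL,\cM))=0 .\]
So for some $m$ the inclusion $\cL(-mD)\to\cL$ lifts to $\cK$. The cone $\cQ$ of a lift maps to $\cL/\cL(-mD)$, and the homotopy pull-back of $\cL$ along this map is $\cK$. As $\cQ$ is perfect over $\cO_X$, a truncated resolution gives a representative of the required form.
\end{proof}

\subsection{Selmer complexes}\label{selmer}
We fix a local condition. For a coherent ideal $J\subset\cO_X(-(c+m)D)$ we use \eqref{lin} to define
\begin{align*}
\cS(J)&=\fib\bigl(B(J)\oplus(J\otimes\cQ)\to J\cL/J\cL(-mD)\bigr),\\
\cK(J)&=\fib\bigl(J\cL\oplus(J\otimes\cQ)\to J\cL/J\cL(-mD)\bigr)\cong J\otimes^{\mathbb L}\cK .
\end{align*}
The complex $R\Gamma(X,\cK(J))$ has finite cohomology and finite Tor-dimension over $\Lambda/p$. It is therefore perfect over $\Lambda/p$, and hence over $\Lambda_p$.

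Let $\cS$ be a bounded complex of sheaves of $\Lambda$-modules on $X$, let $\ell$ be a prime, and put $C_\ell=R\varprojlim_n R\Gamma(\overline X,\cS)/\ell^n$. With $T=1-t$ and $\tau\in1+\ell\Z_\ell$ we set
\[ \bS_\ell=\fib\bigl(1-t\Fr\mid C_\ell[[T]]\bigr),\qquad S_\ell(\tau)=\fib\bigl(1-\tau\Fr\mid C_\ell\bigr). \]
Thus $S_\ell(\tau)$ is the derived specialisation of $\bS_\ell$ at $t=\tau$. The complex $S_\ell(1)$ is the derived $\ell$-adic completion both of $R\Gamma(X,\cS)$ and of the Weil-\'etale complex
\[ R\Gamma_W(X,\cS)=\fib\bigl(1-\Fr\mid R\Gamma(\overline X,\cS)\bigr). \]

\section{Statements of the main results}\label{sS}

\subsection{Relative $K$-theory}\label{Kth}
The reduced norm identifies $K_1(\Q_\ell\otimes\Lambda)$ with $\zeta_\ell^\times$. The connecting homomorphism is therefore a map
\[ \partial_\ell:\zeta_\ell^\times\to K_0(\Lambda_\ell,\Q_\ell\otimes\Lambda), \]
whose kernel is the compact open subgroup $\Nrd(\Lambda_\ell^\times)$. The direct sum of the target groups over all $\ell$ is $K_0(\Lambda,\Q\otimes\Lambda)$; see \cite{BF}. A perfect complex $C$ with finite cohomology has an Euler characteristic $\chi(C)$ in this relative group. We normalise it so that $P\xrightarrow{a}P$, placed in degrees $0$ and $1$, has Euler characteristic $\partial_\ell(\Nrd a)$.

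Let $\bS$ be a perfect complex of $\Lambda_\ell[[T]]$-modules whose cohomology is torsion over $\Z_\ell[[T]]$. Represent it by modules $P^i[[T]]$ with $P^i$ projective over $\Lambda_\ell$. A contraction over the fraction field of $\Z_\ell[[T]]$ gives an isomorphism $\theta$ from the even part to the odd part. Choose an isomorphism $u:\Q_\ell\otimes P^{\rm ev}\to\Q_\ell\otimes P^{\rm odd}$, for example a specialisation of $\theta$. Let $\ord(\bS)$ and $\xi^*\in\zeta_\ell^\times$ be the componentwise order and leading coefficient of $\Nrd(u^{-1}\theta)$ at $T=0$, and set
\[ \chi^*(\bS)=[P^{\rm ev},u,P^{\rm odd}]+\partial_\ell(\xi^*). \]
Since $\ker\partial_\ell$ is open, the specialisation at any $\tau\neq1$ sufficiently close to $1$ satisfies
\begin{equation}\label{asym}
\chi(S(\tau))=\chi^*(\bS)+\partial_\ell\bigl((1-\tau)^{\ord(\bS)}\bigr).
\end{equation}
This property characterises the pair $(\ord(\bS),\chi^*(\bS))$. To see this, take $1-\tau=\ell^k$ and $1-\tau=\ell^{k+1}$, and use the compactness of $\ker\partial_\ell$.

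The complex $\bS/T^2$ defines Bockstein maps $\beta:H^i(S(1))\to H^{i+1}(S(1))$. Suppose that they form an exact sequence after tensoring with $\Q$. Then the localisation of $\bS$ at the prime $(T)$ is a sum of shifted complexes $V\xrightarrow{T}V$, and $\chi^*(\bS)$ is the refined Euler characteristic $\chi(S(1),\beta)$; compare \cite[\S3]{BV} and \cite[Prop.~5.1]{BKK}. In particular $\chi^*(\bS)=\chi(S(1))$ if $S(1)$ has finite cohomology.

\subsection{The main results}
We fix any $N\ge c+m$ and put $J=\cO_X(-ND)$ and $\cS=\cS(J)$. We set $\chi_p^{\rm coh}=\chi(R\Gamma(X,\cK(J)))$, and $\chi_\ell^{\rm coh}=0$ for $\ell\neq p$.

\begin{theorem}\label{main}
Let $B$ be as in {\rm (G)} or {\rm (O)}. For every choice of the data in \S\ref{sA} and every prime $\ell$, including $\ell=p$, the following claims hold.
\begin{itemize}
\item[(i)] The complex $\bS_\ell$ is perfect over $\Lambda_\ell[[T]]$, its cohomology is torsion over $\Z_\ell[[T]]$, and $\ord(\bS_\ell)=r$.
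\item[(ii)] In $K_0(\Lambda_\ell,\Q_\ell\otimes\Lambda)$ one has $\partial_\ell(Z^*)=\chi^*(\bS_\ell)-\chi_\ell^{\rm coh}$.
\end{itemize}
\end{theorem}

The counterpart of the finiteness of the Tate--Shafarevich group is the finite generation of Weil-\'etale cohomology. It is needed only to assemble these formulas into one over $\Lambda$.

\begin{corollary}\label{global}
Suppose that $\bigoplus_iH^i_W(X,\cS)$ is finitely generated. Then $R\Gamma_W(X,\cS)$ is perfect over $\Lambda$, its Bockstein sequence is rationally exact, and
\[ r_\rho=\sum_i(-1)^{i+1}\,i\dim\Hom_\Lambda\bigl(V_\rho,\overline\Q\otimes H^i_W(X,\cS)\bigr). \]
Moreover, in $K_0(\Lambda,\Q\otimes\Lambda)$ one has
\[ \sum_\ell\partial_\ell(Z^*)=\chi(R\Gamma_W(X,\cS),\beta)-\chi_p^{\rm coh}. \]
\end{corollary}

\begin{corollary}\label{curves}
Let $A$ be an abelian variety over a global function field $K$, and let $L/K$ be a finite Galois extension. If one primary component of $\Sha(A/L)$ is finite, then all parts of \cite[Conj.~4.3]{BKK} hold for $A$ and $L/K$.
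\end{corollary}

\begin{example}
Take $G$ trivial and $U=X$, and suppose that $\bigoplus_iH^i(X,\cA)$ is finite. The theorem then says that
\[ Z(1)=\pm\, p^{\chi(X,\Lie\cA)}\prod_i\#H^i(X,\cA)^{(-1)^{i+1}}, \]
where $\chi(X,\Lie\cA)$ is the Euler characteristic over $\F_p$. For the N\'eron model of $A$ this is a form of the Birch and Swinnerton-Dyer formula in rank zero.
\end{example}

\section{Preliminary results}\label{sP}

We fix a prime $\ell$ and omit it from the notation where possible.

\subsection{A reformulation}
Consider triples $(\cS,\cK,Z)$ on a projective $\F_p$-scheme $X$, where $\cS$ is as in \S\ref{selmer}, $\cK$ is a bounded complex of coherent $\cO_X\otimes\Lambda$-modules with $R\Gamma(X,\cK)$ perfect over $\Lambda/p$, and $Z\in\zeta(t)^\times$. We call a triple \emph{good} if $S(1)/\ell$ is perfect over $\Lambda/\ell$ and if, for all but finitely many $\tau\in1+\ell\Z_\ell$, the complex $S(\tau)$ has finite cohomology and
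\begin{equation}\label{good}
\partial_\ell(Z(\tau))=\chi(S(\tau))-\chi(\Z_\ell\otimes R\Gamma(X,\cK)).
\end{equation}
The first condition implies that $\bS$ and all $S(\tau)$ are perfect, by derived completeness. The second then implies that $\bS$ has torsion cohomology. In view of the characterisation \eqref{asym}, Theorem \ref{main} follows if $(\cS(J),\cK(J),Z)$ is good.

We use the following two facts repeatedly.
\begin{itemize}
\item[(a)] Suppose that the complexes in three triples form exact triangles, and that the middle function is the product of the other two. If two of the triples are good, then so is the third.
\item[(b)] The triple $(\cK,\cK,1)$ is good. Indeed $S(\tau)\cong\Z_\ell\otimes R\Gamma(X,\cK)$ for every $\tau$, by the Artin--Schreier sequence.
\end{itemize}

\subsection{Reduction to affine space}
Put $R=\F_p[x_1,\dots,x_d]$. Every finitely generated projective $R\otimes\Lambda$-module has the form $R\otimes E$ with $E$ projective over $\Lambda_p$. To see this, one may divide $\Lambda/p$ by its nilpotent radical. The quotient is a product of matrix algebras over finite fields, and the Quillen--Suslin theorem applies.

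Suppose that $B$ is a group scheme over $\A^d$ with $\Lie B=R\otimes E_0$. We then take $X=\PP^d$, let $D$ be the hyperplane at infinity, put $\cL=\cO_X\otimes E_0$, and write $B_N$ for $B(\cO_X(-ND))$. By \eqref{lin}, (a) and (b), the goodness of $(B_N,\cL(-ND),Z)$ for large $N$ depends neither on $N$ nor on the identification of $\Lie B$ with $R\otimes E_0$. The same is true of the validity of \eqref{good} for each individual $\tau$.

The essential case is the following, which is proved in \S\ref{keyproof}.

\begin{proposition}\label{key}
Let $B$ be a torus or an abelian scheme over $\A^d$ with an action of $\Lambda$. Assume that $\Lie B$, and in the abelian case also $\omega_{B^t}$, is projective over $R\otimes\Lambda$. Then $(B_N,\cL(-ND),Z)$ is good for $\ell=p$ and all large $N$.
\end{proposition}

\begin{proposition}\label{reduce}
Proposition \ref{key} implies Theorem \ref{main}.
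\end{proposition}

\begin{proof}
For $J\subset\cO_X(-(c+m)D)$ let $Z_J$ be the Euler product over $X\setminus V(J)$. Call $J$ good if $(\cS(J),\cK(J),Z_J)$ is good. We show that every $J$ is good.

\emph{Step 1: goodness depends only on the set $V(J)$.}
Suppose that $J^+(mD)\subset J'\subset J$. Both $\cS(J')$ and $\cS(J)$ contain $B(J'(-mD))$. By \eqref{lin}, their quotients by this sheaf are the quotients of $\cK(J')$ and $\cK(J)$ by $J'\cL(-mD)$. So $\cS(J')\to\cS(J)$ and $\cK(J')\to\cK(J)$ have isomorphic cones, and $J$ is good if and only if $J'$ is.

If $J'\subset J$ is any ideal with the same zero set, put $I=J((c+m-1)D)$. Then $V(I)=V(J)$, and the ideals $J'+JI^i$ connect $J$ to $J'$ by finitely many steps of the above kind. Two arbitrary ideals with the same zero set are compared through their intersection.

\emph{Step 2: noetherian induction.}
Let $i:X_1\to X$ be the schematic closure of a closed subscheme of $U$, with ideal $I_1$. The divisor, the charts and the local condition restrict to $X_1$. There is an exact sequence
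\[ 0\to B(J\cap I_1)\to B(J)\to i_*B(J\cO_{X_1})\to0, \]
by smoothness over $U$ and by Lemma \ref{small}(i) along $D$. A local equation of $D$ is not a zero-divisor on $J\cO_{X_1}$, so there are similar sequences for $\cS$ and $\cK$.

By noetherian induction and (a) we may therefore replace $J$ by $J\cap I_1$ whenever $X_1\ne X$. If $X$ is not integral, at most two such replacements make $J$ nilpotent. A nilpotent ideal is good by Step 1, since the zero ideal is good. So we may assume that $X$ is integral, of dimension $d$ say, and that $J\ne0$. We may also replace $X\setminus V(J)$ by any dense open subset $U_0$.

\emph{Step 3: passage to $\PP^d$.}
Given a dense open subset of $X$, a theorem of Kedlaya \cite[Th.~1]{Ke1} provides a finite morphism $f:X\to\PP^d$, \'etale over $\A^d$, such that $f^{-1}(\A^d)$ lies in that subset. We may thus assume that $U_0=f^{-1}(\A^d)$, that $B$ has a single presentation \eqref{chart} over $\cO(U_0)$, and that $J$ is the $N$-th power of the ideal of the pull-back of the hyperplane at infinity, with $N$ large.

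Let $B'=\Res_{U_0/\A^d}B$, whose Euler product is $Z_J$. Choose a lattice $\cL'=\cO_{\PP^d}\otimes E_0$ for $B'$, and integers $k,k'$ with
\[ (f_*\cL)(-k')\subset\cL'(-k)\subset f_*(\cL(-mD)). \]
For large $N$, the subsheaf of $f_*B(J)$ that corresponds under \eqref{lin} to $\cL'(-N-k)$ is $B'_{N+k}$. Indeed, the Weil restriction of the presentation \eqref{chart} is a presentation of the same form, and the two integral structures on its coordinates differ by a bounded power of $z$. The two parametrisations $a\mapsto\pt a$ therefore agree, by the uniqueness in Lemma \ref{small}(i).

It follows that $f_*\cS(J)/B'_{N+k}\cong f_*\cK(J)/\cL'(-N-k)$. Since $f_*$ is exact, it remains to prove that $(B'_N,\cL'(-N),Z_J)$ is good for large $N$.

\emph{Step 4: the structure of the group.}
In case (G), let $\cA^0$ be the identity component of the generic fibre of $\cA$. The images $p^i\cA^0$ stabilise. Their limit is $p$-divisible, and hence is an extension of an abelian variety by a torus. Each quotient $p^i\cA^0/p^{i+1}\cA^0$ is smooth, connected and killed by $p$, and so is the kernel of a smooth surjection of vector groups \cite[App.~B.1]{CGP}. We choose $U_0$ small enough that these exact sequences, and the one defining the component group, extend over it.

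Weil restriction turns each of them into an exact sequence $0\to B^1\to B^2\to B^3\to0$ over $\A^d$. The sequence of Lie algebras splits over $R\otimes\Lambda$, so we may take $\cL^2=\cL^1\oplus\cL^3$. Then $0\to B^1_N\to B^2_N\to B^3_N\to0$ is exact for large $N$. To check this at the boundary, let $y^1$ be the coordinates of $B^2$ along $\cL^1$, and apply Lemma \ref{small}(iii) to $y^1|_{B^1}$ and to the product of $y^1$ with $B^2\to B^3$. By (a), we are reduced to the following cases, the last of which includes (O).

If $B'$ is a vector group with linear action, then $B'_N=\cL'(-N)$ and $Z_J=1$, so (b) applies.

If $B'$ is finite \'etale, then $B'_N=j_!B'$, $\cL'=0$ and $Z_J=1$. The stalks of $B'$ are induced $G$-modules, so $C_\ell$ has finite Tor-dimension. It has finite cohomology because $\PP^d$ is proper. Hence it is perfect, and $\chi(S(\tau))=\chi(C_\ell)-\chi(C_\ell)=0$.

If $B'$ is a torus or an abelian scheme and $\ell=p$, we apply Proposition \ref{key}. If $\ell\ne p$, the stalks of $B'_N$ at the boundary are uniquely $\ell$-divisible by Lemma \ref{small}(iii). Hence $C_\ell=R\Gamma_c(\overline{\A}{}^d,T_\ell B')[1]$. This complex is perfect, and \eqref{good} is Grothendieck's trace formula \cite[Rapport]{SGA}.
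\end{proof}

\section{Syntomic cohomology}\label{sSyn}

In this section and the next, $B$ is as in Proposition \ref{key}, $X=\PP^d$, and $D$ is the hyperplane at infinity. We lift $X$ to $\PP^d_{\Z_p}$, with the Frobenius lift $\sigma(x_i)=x_i^p$. Every \'etale $X$-scheme then has a canonical formal lift with an action of $\sigma$. When $d=0$, all statements about $D$ are vacuous.

\subsection{Dieudonn\'e modules}
Let $Y$ be a smooth affine $\F_p$-scheme with a formal lift and a Frobenius lift, and let $\Gamma$ be a $p$-divisible group over $Y$. We write $M(\Gamma)$ for the value on the lift of the Dieudonn\'e crystal \cite{BBM} of the Cartier dual of $\Gamma$. This functor is covariant and exact. The module $M(\Gamma)$ has a connection $\nabla$, a Frobenius $\varphi$, and a surjection onto $\Lie\Gamma$, whose kernel we denote by $F(\Gamma)$.

The map $\varphi_1=\varphi/p$ sends $F(\Gamma)$ to $M(\Gamma)$ and preserves $M(\Gamma)\otimes\Omega^i$ for $i\ge1$. For $\Gamma=\Q_p/\Z_p$, both $F$ and $M$ are the structure sheaf and $\varphi_1=\sigma$. We let $\Syn(\Gamma)$ be the total complex, starting in degree zero, of the square of \'etale sheaves
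\begin{equation}\label{square}
\begin{CD}
F(\Gamma) @>{1-\varphi_1}>> M(\Gamma)\\
@V{\nabla}VV @VV{\nabla}V\\
M(\Gamma)\otimes\Omega^1 @>{1-\varphi_1}>> M(\Gamma)\otimes\Omega^1 .
\end{CD}
\end{equation}
The usual syntomic complex has further rows for $i\ge2$. These are acyclic, because $\varphi_1$ is divisible by $p$ on them.

If $Y$ lies over $\A^d$ and $Q\in B(Y)$, we write $\Gamma_Q$ for the $p$-divisible group of the one-motive $[\Z\xrightarrow{Q}B]$. It is an extension of $\Q_p/\Z_p$ by $B[p^\infty]$. We use the following known results.
\begin{itemize}
\item[(D1)] The complex $\Syn(\Gamma)/p^n$ is isomorphic to the derived direct image of $\Gamma[p^n]$ from the flat site to the \'etale site, naturally in $\Gamma$ and compatibly with short exact sequences. For odd $p$ this is \cite[Th.~1.1]{TV}. For $p=2$ it follows from \cite{ALB}, as explained in the proof of \cite[Lem.~6.1]{BKK}; see also \cite[Prop.~8.1.1]{MM}.
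\item[(D2)] The functor from overconvergent to convergent $F$-isocrystals on $Y$ is fully faithful, and overconvergence can be tested after a dominant base change of smooth varieties \cite[Th.~5.3, Cor.~5.9]{Ke2}.
\item[(D3)] The $F$-isocrystals of $B[p^\infty]$ and $\Gamma_Q$ are overconvergent. For abelian schemes see \cite[\S3.3 and \S4]{Am}. For tori, (D2) reduces the claim to the classical Kummer extension over $\mathbb G_m$, whose connection is given by $d\log$.
\end{itemize}

We abbreviate $M=M(B[p^\infty])$, $F=F(B[p^\infty])$, $\Omega=M\otimes\Omega^1$ and $\Syn=\Syn(B[p^\infty])$.

\subsection{The Kummer map}
Let $\cE$ be the sheaf on $\A^d$ of pairs $(Q,s)$, where $Q$ is a section of $B$ and $s\in F(\Gamma_Q)$ lifts $1\in F(\Q_p/\Z_p)$. As $\Gamma_{Q+Q'}$ is canonically the Baer sum of $\Gamma_Q$ and $\Gamma_{Q'}$, there is an exact sequence of sheaves of $\Lambda$-modules
\[ 0\to F\to\cE\to B\to0 . \]
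The identity of $F$ and the map $(Q,s)\mapsto((1-\varphi_1)s,\nabla s)\in M\oplus\Omega$ define a morphism of complexes $\alpha:[F\to\cE]\to\Syn[1]$.

\begin{lemma}\label{interior}
The morphism $\alpha$ induces an isomorphism $B\otimes^{\mathbb L}\Z/p^n\cong(\Syn/p^n)[1]$ on $\A^d$.
\end{lemma}

\begin{proof}
By (D1) and the smoothness of $B$, both sides have cohomology sheaves $B[p^n]$ in degree $-1$ and $B/p^nB$ in degree $0$, and no others. In degree $0$, the map $\alpha$ sends $Q$ to the image of $1$ under the connecting homomorphism of the extension $\Gamma_Q$. By (D1) this is the Kummer class of $Q$, up to a constant unit. So $\alpha$ is bijective in this degree.

In degree $-1$ the stalks are finite groups of equal order, so it suffices to prove injectivity. Here $Q$ is sent to the class of $p^n(Q,s)\in F$ modulo $p^n$. We may test this over an algebraic closure $k$ of the function field, using the $\sigma$-equivariant map from the lift to $W(k)$. Take $s$ to be the element defined by a compatible system of $p$-power division points of $Q$. Then $p^n(Q,s)$ is an element of $T_pB(k)$ whose $n$-th component is $Q$. Since $W(k)\otimes T_pB(k)$ is a direct summand of $W(k)\otimes F$, this element is nonzero modulo $p^n$ if $Q\ne0$.
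\end{proof}

\subsection{Estimates at infinity}
Choose a chart $W$ over $R$, with $dy$ dual to a $\Z_p$-basis of $E_0$. Lift $h$ to polynomials $\tilde h\in(y,w)^2$ over $\Z_p[x]$, and let
\[ O^\dagger=\Z_p[x,y,w]^\dagger/(w-\tilde h) \]
be the weakly complete lift of $\cO(W)$. By \'etaleness, a lift of a point of $W$ is uniquely specified by lifts of $x$ and $y$. In particular, $\sigma(y_i)=y_i^p$ defines a Frobenius lift on $O^\dagger$ that preserves the ideal $(y,w)$.

Let $Q\in B(W)$ be the tautological point. By (D2) and (D3) we can choose an \emph{overconvergent} element $\mathbf s\in F(\Gamma_Q)$ that lifts $1$. Indeed, approximate any lift of $1$ modulo $p$ by an overconvergent element, and divide that element by its image in $1+pO^\dagger$. After subtracting an element pulled back from $\A^d$, we may assume that $\mathbf s$ restricts at the origin to the canonical splitting of $\Gamma_0$.

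Put $\eta_i=\nabla_{\partial/\partial y_i}\mathbf s$. Define $\lambda:\Lie B\to M/F$ by sending $\partial/\partial y_i$ to the class of $\eta_i(0)$.

\begin{lemma}\label{KS}
The map $\lambda$ is an isomorphism of $R\otimes\Lambda$-modules.
\end{lemma}

\begin{proof}
Consider a geometric point with values in $k$, and let $v\in\Lie B_k\subset B(k[\varepsilon])$. Up to sign, $\lambda(v)$ measures the failure of the horizontal extension of the canonical splitting to preserve the Hodge filtration of $\Gamma_v$. This description is functorial in $B$, so $\lambda$ is $\Lambda$-linear.

If $\lambda(v)=0$, the splitting lifts to $\Gamma_v$ by Grothendieck--Messing theory \cite{Me}. On $p$-torsion this gives $v=pv'$ for some $v'\in B(k[\varepsilon])$ that reduces to zero. Such a point $v'$ is killed by $p$, so $v=0$. Thus $\lambda$ is a fibrewise injective map of vector bundles of equal rank.
\end{proof}

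Write $F/pM=R\otimes E_1$, with $E_1$ projective over $\Lambda_p$; this module is $\omega_{B^t}$ in the abelian case and zero for a torus. Let $M^\dagger\subset M$ be the module of overconvergent global sections. It is finite projective over $R^\dagger=\Z_p[x]^\dagger$ and has the same reduction modulo $p$ as $M$. By projectivity and Nakayama's lemma there are $\Lambda$-equivariant identifications
\begin{equation}\label{bases}
M^\dagger=R^\dagger\otimes(E_0\oplus E_1),\qquad M^\dagger\cap F=R^\dagger\otimes(pE_0\oplus E_1),
\end{equation}
such that the induced map $R\otimes E_0\to M/F$ is $\lambda$. From now on we identify $M/F$ with $R\otimes E_0$ in this way. We take coordinates on $F$, $M$ and $\Omega$ with respect to $\Z_p$-bases of the lattices in \eqref{bases} and the forms $dx_i$.

Let $\fo$ be the strict henselisation of $X$ at a closed point of $D$, or its completion. Let $\tfo$ be its canonical $p$-adic lift, and let $z=1/x_i$ be a local equation of $D$. Over $\fo[1/z]$ we evaluate crystals on the $p$-adic completion of $\tfo[1/z]$. For an element $\mu$ of $F$, $M$ or $\Omega$ over this ring, we set
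\[ \nu_k(\mu)=\sup\{e:\text{all coordinates of $\mu$ lie in $z^e\tfo$ modulo $p^k$}\}. \]
For large $N$, a vector $a\in z^N\tfo^g$ determines a point $\pt a$ by reduction modulo $p$, and also a lift of that point. The $w$-coordinates of the lift lie in $z^N\tfo$, by Hensel's lemma. We write $\mathbf s(a)\in\cE$ for the pull-back of $\mathbf s$ along this lift.

\begin{lemma}\label{est}
There is an integer $c_1\geq1$, independent of the point of $D$, such that the following claims hold for all $k\ge1$, all $N\ge c_1$, and all $a,a',a''\in z^N\tfo^g$.
\begin{itemize}
\item[(i)] One has $\nu_k(\nabla\mu)\ge\nu_k(\mu)-c_1k$ for $\mu$ in $F$ or $M$, and $\nu_k(\varphi_1\mu)\ge p\nu_k(\mu)-c_1k$ for $\mu$ in $F$ or $\Omega$.
\item[(ii)] If $\pt a+\pt{a'}=\pt{a''}$, then $\mathbf s(a)+\mathbf s(a')-\mathbf s(a'')\in F$ has $\nu_k\ge N-c_1k$. The same bound holds for $\gamma\mathbf s(a)-\mathbf s(a')$ if $\gamma\pt a=\pt{a'}$, where $\gamma$ is $1$ or one of the chosen generators of $\Lambda$.
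\item[(iii)] Both $\nabla\mathbf s(a)$ and $(1-\varphi_1)\mathbf s(a)$ have $\nu_k\ge N-c_1k$. The image of $(1-\varphi_1)\mathbf s(a)$ in $M/F$ is congruent to $a$ modulo $z^{N+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Modulo $p^k$, a fixed element $f\in O^\dagger$ is a polynomial of degree $O(k)$. Since $x_i\in z^{-1}\tfo$, this proves (i). It also shows that
\begin{equation}\label{eval}
\nu_k(f(a))\ge eN-O(k)\qquad\text{if }f\in(y,w)^e .
\end{equation}

We need a bound for derivatives as well. Fix a large $b$, and say that $f$ has level $e$ if $f=\sum_ip^if_i$ with $\deg f_i\le bi+e$. Levels add under multiplication, and each $\partial/\partial y_i$ raises the level by a bounded amount. For a multi-index $\kappa\ne0$, write $\nabla^\kappa$ for the corresponding derivative in the $y$-directions. It follows that the coordinates of $\nabla^\kappa\mathbf s\in M$ have degree $O(k+|\kappa|)$ modulo $p^k$. Substituting the fixed overconvergent elements $\sigma(x),\sigma(y),\sigma(w)$, we get the same bound for $\varphi\nabla^\kappa\mathbf s$.

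If $a\equiv a'$ modulo $p$, the Taylor formula for a crystal gives
\[ \mathbf s(a')-\mathbf s(a)=\sum_{\kappa\ne0}\frac{(a'-a)^\kappa}{\kappa!}\,(\nabla^\kappa\mathbf s)(a). \]
The scalar in the $\kappa$-th term lies in $pz^{N|\kappa|}\tfo$. So this term lies in $pM\subset F$ and has $\nu_k\ge N|\kappa|-O(k+|\kappa|)$. For $N$ greater than a fixed constant, this proves (ii) for $\gamma=1$.

For addition, choose a chart in $B\times B$ that maps into $W$. Lift the addition map by lifting its $y$-coordinates to polynomials of the form $y+y'+(\text{terms of order at least two})$. The pull-back of $\mathbf s$ by this lift, minus its two pull-backs by the projections, is a section of $F$ that vanishes at the origin. It is overconvergent by (D2). So \eqref{eval} proves the claim for one choice of $a''\in z^N\tfo^g$, and the case $\gamma=1$ extends it to every choice. The same argument applies to the endomorphisms $\gamma$.

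For (iii), we have $\nabla\mathbf s(a)=\sum_i(\nabla_{\partial/\partial x_i}\mathbf s)(a)\,dx_i+\sum_i\eta_i(a)\,da_i$. The sections $\nabla_{\partial/\partial x_i}\mathbf s$ vanish at the origin, and $\partial/\partial x_i$ preserves $z^N\tfo$. So \eqref{eval} gives the first bound.

Put $\delta=(\sigma(a)-a^p)/p\in z^{pN}\tfo^g$. The Taylor formula between the lifts $a^p$ and $\sigma(a)$ gives
\begin{equation}\label{frob}
(1-\varphi_1)\mathbf s(a)=\bigl((1-\varphi_1)\mathbf s\bigr)(a)-\sum_{\kappa\ne0}\frac{p^{|\kappa|-1}}{\kappa!}\,\delta^\kappa\,(\varphi\nabla^\kappa\mathbf s)(a).
\end{equation}
The coefficients $p^{|\kappa|-1}/\kappa!$ lie in $\Z_p$, so the sum has $\nu_k\ge pN-O(k)$. The section $(1-\varphi_1)\mathbf s$ vanishes at the origin, and its derivative in $y_i$ is $\eta_i-y_i^{p-1}\varphi(\eta_i)$. It is therefore congruent to $\sum_iy_i\eta_i(0)$ modulo $(y,w)^2$. By \eqref{eval},
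\[ \nu_k\Bigl((1-\varphi_1)\mathbf s(a)-\sum_ia_i\eta_i(0)\Bigr)\ge2N-O(k). \]
This proves the second bound. Taking $k=1$ proves the last assertion.
\end{proof}

\subsection{Comparison with a modulus}
Fix $n\ge2$ and $N\ge6c_1(n+2)$, and put $N'=\lfloor N/2\rfloor$. Let $F_n(N)\subset j_*(F/p^n)$ be the subsheaf defined by $\nu_n\ge N$ along $D$, and define $M_n(N)$ and $\Omega_n(N')$ similarly. Each is a sum of copies of a line bundle on $\PP^d_{\Z/p^n}$. By Lemma \ref{est}(i), the square \eqref{square} restricts to
\begin{equation}\label{squareN}
\begin{CD}
F_n(N) @>{1-\varphi_1}>> M_n(N)\\
@V{\nabla}VV @VV{\nabla}V\\
\Omega_n(N') @>{1-\varphi_1}>> \Omega_n(N'),
\end{CD}
\end{equation}
and $\varphi_1$ strictly increases $\nu_n$ in both rows. We write $\Syn_n(N)$ for the total complex.

\begin{proposition}\label{compare}
There is an isomorphism $B_N\otimes^{\mathbb L}\Z/p^n\cong\Syn_n(N)[1]$ in the derived category of sheaves of $\Lambda/p^n$-modules on $X$.
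\end{proposition}

\begin{proof}
\emph{Step 1: construction of the morphism.}
Let $\cE_N\subset j_*\cE$ consist of the pairs $(Q,s)$ with $Q\in B_N$ such that, at each closed point of $D$,
\[ \nu_{n+1}(s-\mathbf s(a))\ge2N/3\qquad\text{and}\qquad\nu_{n+1}((1-\varphi_1)s)\ge N . \]
Here $a\in z^N\tfo^g$ is any vector with $Q=\pt a$. By Lemma \ref{est}(ii), the first condition does not depend on $a$, and $\cE_N$ is a sheaf of $\Lambda$-modules.

The map $\cE_N\to B_N$ is surjective. Indeed, by Lemma \ref{est}(iii) with $k=n+2$, we can write locally
\[ (1-\varphi_1)\mathbf s(a)=\mu+\mu', \]
where $\mu\in F$ has $\nu_{n+1}(\mu)\ge2N/3$ and $\mu'\in M$ has $\nu_{n+1}(\mu')\ge N$. One power of $p$ is lost here in passing from the coordinates of $M$ to those of $F$. Now $\nu_{n+1}(\varphi_1\mu)\ge4N/3-N/6>N$, so $\mathbf s(a)-\mu$ belongs to $\cE_N$.

Let $\cE_N^0$ be the kernel of $\cE_N\to B_N$. If $\mu\in\cE_N^0$, the same inequality shows that $\mu$ has $\nu_{n+1}\ge N$ as an element of $M$. Hence it has $\nu_n\ge N$ as an element of $F$. Also $\nu_n(\nabla s)\ge2N/3-N/6\geq N'$ for every $(Q,s)\in\cE_N$. Thus $\alpha$ induces a morphism of complexes
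\[ [\cE^0_N\to\cE_N]\to\Syn_n(N)[1]. \]
By adjunction we obtain $B_N\otimes^{\mathbb L}\Z/p^n\to\Syn_n(N)[1]$. This is an isomorphism over $\A^d$ by Lemma \ref{interior}, and it remains to consider the stalks at closed points of $D$.

On such a stalk, the lower arrow of \eqref{squareN} is bijective. For this it suffices to work modulo $p$. After division by $z^{N'}$ the arrow then has the form $v\mapsto v-z\Theta v^{(p)}$, with $\Theta$ a matrix over $\fo$, and Hensel's lemma applies. So we must show that
\begin{equation}\label{stalk}
B_N(\fo)\otimes^{\mathbb L}\Z/p^n\to\bigl[F_n(N)\to M_n(N)\bigr](\fo)
\end{equation}
is an isomorphism, the target being placed in degrees $-1$ and $0$.

\emph{Step 2: complete rings.}
The construction of \eqref{stalk} also applies when $\fo$ is complete, and it is compatible with increasing $N$ while $n$ is fixed. Both sides are then the derived limits of their quotients by the corresponding objects of larger modulus. It therefore suffices to consider the quotients for the moduli $N$ and $N+1$.

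Let $V$ be the free $\Z/p^n$-module $(z^N\tfo/z^{N+1}\tfo)\otimes E_0/p^n$. Both quotients are represented by $V\xrightarrow{p}V$. For the source this follows from \eqref{lin}. For the target it follows from \eqref{bases}, since $\varphi_1$ vanishes on the quotient.

The morphism between them is $\Z/p^n$-linear, so it is represented by endomorphisms $f^{-1},f^0$ of $V$ with $pf^{-1}=pf^0$. By Lemma \ref{est}(iii), $f^0$ is the identity modulo $p$. Since $n\ge2$, so is $f^{-1}$. Hence both are bijective.

\emph{Step 3: henselian rings.}
Let $\fo$ be the strict henselisation and $\hat\fo$ its completion. Multiplication by $p^n$ on $B$ is finite, and $\fo$ is algebraically closed in $\hat\fo$. So any $Q\in B_N(\hat\fo)$ with $p^nQ\in B_N(\fo)$ lies in $B_N(\fo)$. Moreover, the terms of the target of \eqref{stalk} inject into their analogues over $\hat\fo$. By Step 2, it follows that \eqref{stalk} is bijective on $H^{-1}$ and injective on $H^0$.

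For surjectivity on $H^0$, let $\mu\in M$ have coordinates in $z^N\tfo$. Its class lies in the image if and only if one can solve
\begin{equation}\label{system}
(1-\varphi_1)(\mathbf s(a)+\mu_1)\equiv\mu+p^n\mu_2\pmod{p^{n+1}},
\end{equation}
where $a$ and $\mu_2\in M$ have coordinates in $z^N\tfo$, and $\mu_1\in F$ has coordinates in $z^{\lceil2N/3\rceil}\tfo$. By Step 2 there is a solution over $\hat\fo$.

Only finitely many terms of \eqref{frob} are nonzero modulo $p^{n+1}$, because $\nabla$ is quasi-nilpotent. After adjoining $w$ and $\delta$ as unknowns and clearing powers of $z$, we can thus write \eqref{system} as a finite system of polynomial equations over $\tfo/p^k$ in the unknowns and their images under $\sigma$, where $k=n+2$.

Let $u=(u_1,\dots,u_d)$ be the standard affine coordinates of $\PP^d$ near our point. They form a $p$-basis of both $\fo$ and $\hat\fo$, and $\sigma(u_i)=u_i^p$. The lift $\sigma$ gives an embedding $\tfo/p^k\to W_k(\fo)$ under which $\sigma$ becomes the Witt vector Frobenius. Its image is the set of sums
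\[ \sum_{0\le\kappa_i<p^k}\sigma^k(\xi_\kappa)[u]^\kappa,\qquad\xi_\kappa\in W_k(\fo). \]
Indeed, both sets are additively generated by the elements $p^i\tilde b^{\,p^{k-i}}u^\kappa$, with $\tilde b\in\tfo$ and $0\le i<k$. The same description holds for $\hat\fo$. Our system is therefore equivalent to a finite system of polynomial equations over $\fo$ in the Witt components of the $\xi_\kappa$. By Artin's approximation theorem \cite[Th.~1.10]{Ar}, such a system has a solution in $\fo$ if it has one in $\hat\fo$.
\end{proof}

\section{Fredholm determinants}\label{sF}

For $0\le i\le d$, let $\sum_{\gamma\geq0} c^i_\gamma x^\gamma$ be the matrix of $\varphi/p$ on $M\otimes\Omega^i$, with respect to \eqref{bases} and the forms $dx_I$. Its coefficients commute with $\Lambda$. Write $v$ for the least $p$-adic valuation of the entries of a matrix. By overconvergence there are $b_0>0$ and $c_2$ such that $v(c^i_\gamma)\ge b_0|\gamma|-c_2$.

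We define a block matrix $\Phi^i$, indexed by $\alpha,\beta\in\Z_{>0}^d$, by
\[ \Phi^i_{\beta\alpha}=c^i_{p\alpha-\beta}. \]
It describes the action of $\varphi/p$ on the monomials $x^{-\alpha}$, modulo those Laurent monomials in which some exponent is non-negative. Let $\Phi^i_N$ be its truncation to $|\alpha|,|\beta|<N$.

\begin{lemma}\label{fred}
\begin{itemize}
\item[(i)] As $N\to\infty$, the polynomials $\Nrd(1-t\Phi^i_N)$ converge to an entire function $\Delta^i(t)$ with coefficients in $\zeta_p$.
\item[(ii)] Let $\tau\in\Z_p$ satisfy $\Delta^i(\tau)\in\zeta_p^\times$. Then $1-\tau\Phi^i_N$ is invertible over $\Q_p$ for large $N$, and $v((1-\tau\Phi^i_N)^{-1})\ge-o(N)$.
\item[(iii)] One has $Z(t)=\prod_{i=0}^d\Delta^i(t)^{(-1)^{d+i+1}}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a rational number $b$ with $0<b\le b_0$. After extending scalars, conjugate $\Phi^i$ by the diagonal matrix with entries $p^{b|\alpha|}$. The $(\beta,\alpha)$-block of the new matrix has valuation at least
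\[ b(p|\alpha|-|\beta|)-c_2+b|\beta|-b|\alpha|=b(p-1)|\alpha|-c_2, \]
and it vanishes unless $|\beta|\le p|\alpha|$. Every nonzero block removed by truncation thus has $|\alpha|\ge N/p$. So the conjugated truncations converge in operator norm to a completely continuous operator.

By \cite{Se}, the Fredholm determinant of such an operator is entire and depends continuously on the operator, and $1-\tau\Phi^i$ is invertible whenever the determinant is nonzero at $\tau$. Applied to each $\rho$-component, this proves (i). It also shows that the inverses in (ii) are bounded independently of $N$ after conjugation. Undoing the conjugation gives $v((1-\tau\Phi^i_N)^{-1})\ge-bN-O_b(1)$. Since $b$ can be arbitrarily small, (ii) follows.

Claim (iii) is Dwork's trace formula, whose proof we recall. Fix $\rho$ and $q=p^k$. Let $\sum_\gamma f_\gamma x^\gamma$ be the trace of the matrix of $(\varphi/p)^k$ on the $\rho$-component of $M$. Since $\sigma^k(dx_i)=qx_i^{q-1}dx_i$, the forms $dx_I$ contribute
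\[ q^{|I|}\sum_\alpha f_{(q-1)\alpha} \]
to the trace of $(\Phi^{|I|})^k$, where the sum is over $\alpha$ with $\alpha_i\ge0$ for $i\in I$ and $\alpha_i\ge1$ otherwise. On the other hand, $\sum_{\xi^q=\xi}\xi^e$ equals $q$ if $e=0$, equals $q-1$ if $e$ is a positive multiple of $q-1$, and vanishes otherwise. Hence
\[ \sum_i(-1)^{d+i}\tr_\rho\bigl((\Phi^i)^k\bigr)=\sum_{\xi}\sum_\gamma f_\gamma\xi^\gamma, \]
where $\xi$ runs over the Teichm\"uller lifts of the points of $\A^d(\F_q)$. On the fibre of $M$ at such a point, $(\varphi/p)^k$ is the inverse of the $q$-Frobenius endomorphism of $B$. Multiplying by $t^k/k$, summing over $k$ and exponentiating, we obtain (iii).
\end{proof}

\section{Proofs of the main results}\label{sProof}

\subsection{The proof of Theorem \ref{main}}\label{keyproof}
By Proposition \ref{reduce} it suffices to prove Proposition \ref{key}. We need one elementary observation.

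\begin{lemma}\label{lift}
Let $P$ and $S$ be complexes of $\Lambda_p$-modules, and suppose that $p^e$ annihilates $P$ in the derived category. Let $n>e$. For every morphism $P/p^n\to S/p^n$ in the derived category of $\Lambda/p^n$-modules, there is a morphism $P\to S$ with the same reduction modulo $p^{n-e}$.
\end{lemma}

\begin{proof}
The given morphism corresponds by adjunction to a morphism $P\to S/p^n$. The obstruction to lifting it is the composite $P\to S/p^n\to S[1]$. Reduction modulo $p^{n-e}$ multiplies this obstruction by $p^e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $N$ be large and put $n=\lfloor N/6c_1\rfloor-2$. Let $\cH_N$ be the free $\Z_p$-module on the monomials $x^{-\alpha}$ with $\alpha\in\Z_{>0}^d$ and $|\alpha|<N$. The standard \v Cech computation gives
\[ R\Gamma(\PP^d_{\Z/p^n},\cO(-ND))=(\cH_N/p^n)[-d]. \]

On $\overline X$, the cohomology of each term of \eqref{squareN} is obtained by tensoring with $W_n(\overline\F_p)$. On this factor $\varphi_1$ acts by $\sigma$ and $\Fr$ acts by $\sigma^{-1}$. For $\tau\in1+p\Z_p$, the endomorphism $1-\tau\sigma^{-1}$ of $W_n(\overline\F_p)$ is surjective. Its kernel is free of rank one over $\Z/p^n$, and $\sigma$ acts on it by $\tau$. Passing to the fibre of $1-\tau\Fr$ therefore removes this factor and replaces $\varphi_1$ by $\tau\varphi_1$.

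Write $\iota:\cH_N\otimes(pE_0\oplus E_1)\to\cH_N\otimes(E_0\oplus E_1)$ for the inclusion. Let $P_0$ and $P_1$ be the two-term complexes of projective $\Lambda_p$-modules, in degrees $0$ and $1$, with respective differentials
\[ (1-\tau\Phi^0_N)\circ\iota\qquad\text{and}\qquad1-\tau\Phi^1_{N'}. \]
Both maps are integral, and $P_1=0$ if $d=0$. Proposition \ref{compare} gives
\begin{equation}\label{modpn}
S(\tau)/p^n\cong\fib\bigl(P_0/p^n\xrightarrow{\nabla}P_1/p^n\bigr)[1-d].
\end{equation}
In particular $S(1)/p$ is perfect.

Now fix $\tau$ outside the finite set of zeros in $1+p\Z_p$ of the components of the $\Delta^i$. As noted before Proposition \ref{key}, it suffices to verify \eqref{good} for one large $N$, which may depend on $\tau$.

By Lemma \ref{fred}(ii), there is an integer $e=o(N)$ such that $p^e$ is null-homotopic on $P_0$ and on $P_1$. We may therefore assume that $n>3e$. By Lemma \ref{lift}, the reduction of $\nabla$ modulo $p^{n-e}$ lifts to a morphism $P_0\to P_1$. Its fibre $P$ is perfect and annihilated by $p^{2e}$, and \eqref{modpn} gives
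\[ P[1-d]/p^{n-e}\cong S(\tau)/p^{n-e}. \]
A second application of the lemma gives a morphism $P[1-d]\to S(\tau)$ that is an isomorphism modulo $p$. Both complexes are derived $p$-complete, so it is an isomorphism.

Thus $S(\tau)$ has finite cohomology, and $\chi(S(\tau))=(-1)^{d+1}(\chi(P_0)-\chi(P_1))$. Also $R\Gamma(X,\cL(-ND))$ is the cokernel of $\iota$, placed in degree $d$. It follows that
\begin{multline*}
\chi(S(\tau))-\chi(R\Gamma(X,\cL(-ND)))\\
=(-1)^{d+1}\bigl(\partial_p\Nrd(1-\tau\Phi^0_N)-\partial_p\Nrd(1-\tau\Phi^1_{N'})\bigr).
\end{multline*}
Since $\ker\partial_p$ is open, we have $\partial_p\Nrd(1-\tau\Phi^i_N)=\partial_p\Delta^i(\tau)$ for all large $N$. For $i\ge2$ this class is zero, because $\Phi^i$ is divisible by $p$. By Lemma \ref{fred}(iii), the right-hand side is therefore $\partial_p(Z(\tau))$ for large $N$.
\end{proof}

\subsection{The proof of Corollary \ref{global}}
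Finite generation gives $\Z_\ell\otimes R\Gamma_W(X,\cS)=S_\ell(1)$, and this is perfect for every $\ell$. As $\Lambda_\ell$ is hereditary for almost all $\ell$, the complex $R\Gamma_W(X,\cS)$ is perfect over $\Lambda$.

Since $1-t\Fr=(1-\Fr)+T\Fr$, the Bockstein maps are induced by the composites
\[ H^i_W(X,\cS)\to H^i(\overline X,\cS)^{\Fr}\to H^i(\overline X,\cS)_{\Fr}\to H^{i+1}_W(X,\cS). \]
Every element of $H^i(\overline X,\cS)$ is fixed by a power of $\Fr$, so the middle arrow is rationally bijective. The Bockstein sequence is therefore rationally exact. Both formulas now follow from Theorem \ref{main} and the last paragraph of \S\ref{Kth}. \qed

\subsection{The proof of Corollary \ref{curves}}
Parts (i) and (ii) of the conjecture hold by \cite[Th.~4.10(i)]{BKK}. By \cite[Props.~5.3 and 5.6]{BKK}, part (iii) is equivalent to the equality
\begin{equation}\label{bkk}
\partial_G(Z_U^*(A_{L/K},p^{-1}))=\chi^{\rm BSD}_{G,\Q}(A,V_L)-\chi_G^{\rm coh}(A,V_L)+\chi_G^{\rm sgn}(A)
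\end{equation}
in $K_0(\Z[G],\Q[G])$, for one family $V_L$ as in \cite[Lem.~3.4]{BKK}. We use the notation of that article.

Let $X$ be the smooth projective curve with function field $K$, let $D$ be the reduced complement of $U$, and let $B=\Res_{U_L/U}\cA$. For each $v\notin U$ choose a place $w\mid v$. By the normal basis theorem, $\Lie A(L_w)$ contains a free $\cO_v[G_w]$-lattice. The induced lattices define an extension $\cL$ of $\Lie B$ that is locally projective over $\cO_X[G]$. We use the trivial local condition.

Let $V_v\subset B(K_v)=\prod_{w\mid v}A(L_w)$ be the group of points $\pt a$ with $a\in\cL(-ND)\otimes\cO_v$. By \eqref{lin} it has a complete filtration with free $\F_p[G]$-modules as quotients, so it is cohomologically trivial. For large $N$, Lemma \ref{small} shows that the groups $V_v$ and the lattice $\cL(-ND)$ satisfy the conditions of \cite[Lem.~3.4]{BKK}, with $n(w)=\lfloor2N/3\rfloor e(w|v)$. We take $V_L$ to be this family.

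Excision gives an exact triangle
\[ R\Gamma(X,\cS)\to R\Gamma(U,B)\oplus\bigoplus_{v\notin U}V_v\to\bigoplus_{v\notin U}R\Gamma(K_v,B). \]
Here henselisations have been replaced by completions. This changes neither the quotient of the group of points by the small points nor the higher cohomology of $B$; see \cite[I.3.10]{ADT}. Applying $-\otimes^{\mathbb L}(\Q/\Z)[-1]$ gives the triangle that defines the arithmetic cohomology complex in \cite[\S3.2]{BKK}. Hence the complex
\[ \bS'_\ell=R\Hom_{\Z_\ell[[T]]}(\bS_\ell,\Z_\ell[[T]])[-1] \]
specialises at $T=0$ to $\Z_\ell\otimes{\rm SC}_{V_L}(A,L/K)$.

Duality acts on Euler characteristics by the involution that inverts the elements of $G$. This involution sends $Z^*$ to the reduced norm of $Z_U^*(A_{L/K},p^{-1})$, and $\chi^{\rm coh}_p$ to $\chi^{\rm coh}_G(A,V_L)$. So Theorem \ref{main} gives
\[ \partial_G(Z_U^*(A_{L/K},p^{-1}))_\ell=\chi^*(\bS'_\ell)-\chi_G^{\rm coh}(A,V_L)_\ell . \]

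It remains to identify $\chi^*(\bS'_\ell)$. In \cite[Lem.~6.2 and \S9.3]{BKK}, the complex $\Q_\ell\otimes{\rm SC}_{V_L}$ is presented, up to a shift, as the cone of an operator $1-\varphi$. This operator acts on $\ell$-adic cohomology if $\ell\ne p$. If $\ell=p$, it acts on the dual of crystalline cohomology with compact supports, which is formed over a Galois extension where $A$ is semistable and then descended rationally.

The comparisons underlying these presentations are isomorphisms of complexes of \'etale sheaves; for $\ell=p$ see \cite[Th.~1.2]{TV} and the proof of \cite[Lem.~6.1]{BKK}. They are thus compatible with unramified twists. As in \S\ref{keyproof}, twisting by $t\in\Z_\ell[T]/T^2$ replaces $\varphi$ by $t\varphi$. The Bockstein map of $\bS'_\ell$ is therefore the natural map $\ker(1-\varphi)\to\operatorname{cok}(1-\varphi)$, which is denoted $\beta_{A,L,\ell}$ in \cite{BKK}.

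By the results of Schneider and of Kato and Trihan recalled in \cite[Prop.~8.1(i) and \S9.3]{BKK}, this map is $(-1)^{a_\ell}$ times the isomorphism induced by the rational height pairing. In particular it is bijective. The term $\chi_G^{\rm sgn}(A)$ is defined to be the correction for these signs, and no correction is needed when $\ell\nmid|G|$ by \cite[Lem.~9.5]{BKK}. Hence
\[ \chi^*(\bS'_\ell)=\bigl(\chi^{\rm BSD}_{G,\Q}(A,V_L)+\chi_G^{\rm sgn}(A)\bigr)_\ell \]
for every $\ell$, and \eqref{bkk} follows. \qed

\end{document}
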